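\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\Xev}{\mathcal X_{\mathrm{ev}}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Pt}{\mathsf P}
\newcommand{\It}{\mathsf I}
\newcommand{\eps}{\varepsilon}

\title[RSB of arbitrary type]{Replica symmetry breaking of arbitrary type}
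\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which patterns of replica symmetry breaking (RSB) form open phases of mixed $p$-spin Ising spin glasses at positive temperature. At zero external field, every finite sequence of isolated points and intervals describes the support of the Parisi measure on an open set of mixtures. Conversely, for a residual set of mixtures, the support has finitely many components at every temperature and every external field. We also show that one polynomial mixture can pass, as it is cooled, through any prescribed finite list of broken phases in which the origin is isolated. In particular, the number of RSB steps can rise and fall arbitrarily. The constructions unfold a point where the first-variation function of a replica-symmetric model vanishes to high order.
\end{abstract}

\maketitle
\tableofcontents

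\section{Introduction}

The phase of a mean-field spin glass is read from the support of its Parisi measure, the minimizer in the variational formula for the free energy \cite{Parisi}. A single point is replica symmetry, $k+1$ points give $k$-step replica symmetry breaking ($k$-RSB), and an interval gives full replica symmetry breaking. Points and intervals can also coexist, as predicted by Gardner for the Ising pure $p$-spin model \cite{Gardner} and by Crisanti and Leuzzi for spherical mixtures \cite{CL}. We ask for the list of all patterns that can occur, and for the orders in which one model can visit them as the temperature decreases.

The Parisi formula was proved by Guerra, Talagrand and Panchenko \cite{Guerra,Talagrand,Panchenko}. Auffinger and Chen showed that the minimizer is unique \cite{ACunique}, that its support contains the origin at zero field, and that it has a smooth density inside any interval of its support \cite{ACprop}. Jagannath and Tobasco \cite{JTphase} and Chen \cite{Chen} characterized it by a first-variation condition.

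For spherical spins, the functional is explicit. Jagannath and Tobasco used a dual obstacle problem to confine the minimizer of each model to a finite-dimensional family \cite{JTsph}. Talagrand constructed spherical models with many separated overlap regions \cite{TalMult}, and exact examples with two and three steps at zero temperature appear in \cite{AZ,ZhouSph}.

For Ising spins, the support is known only in special families. In the Sherrington--Kirkpatrick model it is an interval, by work of Zhou just below the critical temperature \cite{ZhouSK} and of Lopatto at all lower temperatures \cite{Lopatto}; see \cite{LopattoField} for an external field and \cite{Pei} for mixtures near the critical point. In the pure $p$-spin model, Zhou established a $1$-RSB phase \cite{ZhouI} and a phase consisting of a point and an interval \cite{ZhouII}.

The closest work to ours is that of Aronow and Lopatto \cite{AL}. They proved that, for every $k$, there is an open set of polynomial mixtures whose Parisi measures are $k$-RSB. Their method adds one atom at a time near overlap $1$, and it yields an $r$-RSB-to-$(r+1)$-RSB transition in the coefficient of a high-degree term. To our knowledge, no Ising model was known to have two disjoint intervals in its support, and no bound on the number of components was known outside special families. We realize every finite pattern, show that no other pattern occurs on an open set, and obtain transitions in the temperature alone.

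\subsection{Main results}

A \emph{mixture} is a series $\xi(q)=\sum_{p\ge2}c_pq^p$ with $c_p\ge0$, $c_2>0$ and $\sum_p2^pc_p<\infty$. Let $\X$ be the set of mixtures with the metric $\sum_p2^p|c_p-\tilde c_p|$, and let $\Xev$ be the subset of even ones. The condition $c_2>0$ removes only a closed nowhere dense set from a complete space, so $\X$ and $\Xev$ are Baire spaces.

The model with mixture $\xi$ and external field $h$ has Hamiltonian $H_N(\sigma)+h\sum_i\sigma_i$ on $\{-1,1\}^N$, where $H_N$ is centered Gaussian with covariance $N\xi(\sigma^1\cdot\sigma^2/N)$. At inverse temperature $\beta$, we replace $\xi$ by $\beta^2\xi$. The Parisi measure is the probability measure $\mu$ on $[0,1]$ that minimizes
\[
 u_\mu(0,h)-\frac12\int_0^1q\,\xi''(q)\mu([0,q])\dd q,
\]
where $\partial_qu_\mu=-\frac12\xi''(q)\bigl(\partial_x^2u_\mu+\mu([0,q])(\partial_xu_\mu)^2\bigr)$ and $u_\mu(1,x)=\log\cosh x$.

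The \emph{type} of a measure is its support, up to increasing homeomorphisms of $\R$. A type is \emph{finite} if it has finitely many connected components. We record a finite type as a \emph{word}, listing from left to right a letter $\Pt$ for each isolated point and a letter $\It$ for each interval. Thus $k$-RSB is $\Pt^{k+1}$, the Sherrington--Kirkpatrick phase is $\It$, and the Gardner phase is $\Pt\It$.

\begin{theorem}\label{thm:main}
Let $h=0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every nonempty word $\mathsf w$, there is an even polynomial $\xi\in\X$ such that every mixture in a neighborhood of $\xi$ has a Parisi measure of type $\mathsf w$.
\item The mixtures whose Parisi measure is not of finite type form a nowhere dense subset of $\X$.
\end{enumerate}
Hence a type occurs on a nonempty open set of mixtures if and only if it is finite.
\end{theorem}

The words $\Pt^{k+1}$ give the open $k$-RSB phases whose existence was proved in \cite[Theorem~1.1]{AL}. Our second theorem places any finite list of phases on the temperature axis of one model.

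\begin{theorem}\label{thm:temperature}
Let $h=0$, and let $\mathsf w_1,\dots,\mathsf w_\ell$ be words of length at least two that begin with $\Pt$. There exist an even polynomial $\xi\in\X$ and $0<\beta_1<\dots<\beta_\ell$ such that, for each $i$, the Parisi measure of $\beta^2\tilde\xi$ has type $\mathsf w_i$ whenever $(\beta,\tilde\xi)$ is close to $(\beta_i,\xi)$.
\end{theorem}

For example, given any positive integers $k_1,\dots,k_\ell$, some mixture is successively $k_1$-RSB, \dots, $k_\ell$-RSB on intervals of decreasing temperature. A model can also have many intervals in its support and become $1$-RSB on further cooling.

Part (ii) of Theorem~\ref{thm:main} holds in the following stronger form.

\begin{theorem}\label{thm:generic}
For every $R>1$, there is an open dense set $\mathcal U_R\subset\X$ such that the Parisi measure of $\beta^2\xi$ has finite type for all $\xi\in\mathcal U_R$, $\beta^2\in[1/R,R]$ and $|h|\le R$. Consequently, for a residual set of mixtures, the type is finite at every $\beta>0$ and every $h\in\R$. The same holds with $\Xev$ in place of $\X$.
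\end{theorem}

By \cite[Theorem~2]{ACprop}, a zero-field Parisi measure of finite type is a sum of finitely many atoms and a smooth density on finitely many open intervals.

We do not prove that the type is finite for \emph{every} mixture. Proposition~\ref{prop:flat} shows that an exception would have to satisfy infinitely many equations at one point. Also, Theorem~\ref{thm:temperature} does not describe the phases between the $\beta_i$. Our examples put little mass away from the origin, and their $k$-RSB mixtures have more terms than the $k+1$ used in \cite{AL}.

\subsection{Ideas of the proof}

The Parisi measure $\nu$ is supported on the minimizers of a first-variation function $F$. In a suitable time variable,
\[
 F^{(4)}=g\dd t+B\,\nu,\qquad B>0,
\]
where $g$ and $B$ depend on the whole of $\nu$. This is the equation of an elastic beam resting on an obstacle, with $\nu$ as the reaction force.

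\emph{Step 1: Create contact points of high order.}
The measure $\delta_0$ is the Parisi measure exactly when $\xi$ lies below a universal function $\Xi$. Near $q=1$, the function $\Xi''$ is asymptotically a Laplace transform of a positive measure. Gaussian quadrature for this transform gives polynomials with positive coefficients that touch $\Xi$ from below to any order. As in \cite{AL}, terms of high degree act only near $q=1$. This is Section~\ref{sec:contact}.

\emph{Step 2: Unfold the contact points.}
Near such a point, the rescaled equation is the beam problem with an arbitrary polynomial load, and its contact set can be any finite union of points and intervals. A fixed-point argument corrects the nonlocal errors. With several contact points, cooling moves the mass from one to the next, and each can carry its own pattern. This is Section~\ref{sec:unfolding}.

\emph{Step 3: Exclude infinitely many gaps.}
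At a point where gaps accumulate, all derivatives of $\xi$ are determined by $\nu$. We show that $\nu$ depends in a Lipschitz way on the first two derivatives of $\xi$. A rapidly oscillating perturbation changes the higher derivatives much more than it changes $\nu$, so this coincidence is not generic. This is Section~\ref{sec:generic}.

\section{First variation and stability}\label{sec:variation}

\subsection{The first-variation criterion}

We take $t=\xi'(q)$ as time. This removes the mixture from the Parisi equation, as in \cite{Mourrat}. For a probability measure $\nu$ on $[0,T]$, write $m(t)=\nu([0,t])$, and let $u$ solve
\begin{equation}\label{eq:pde}
 u_t+\tfrac12\bigl(u_{xx}+m(t)u_x^2\bigr)=0,\qquad u(T,x)=\log\cosh x-T/2.
\end{equation}
Increasing $T$ only extends $u$ by $\log\cosh x-t/2$. Set $u_j=\partial_x^ju$.

We use the following facts \cite[Propositions~1 and~2]{ACprop}, \cite[Theorem~4]{JTdyn}. The function $u(t,\cdot)$ is even. For $j\ge1$, the function $u_j$ is bounded and continuous, and depends continuously on $\nu$ in the uniform norm. Moreover, $|u_1|<1$ and $c\sech^2x\le u_2\le1$. By compactness, these bounds are uniform in $\nu$ for fixed $T$. By \eqref{eq:pde}, each $u_j$ is Lipschitz in $t$, and It\^o's formula applies.

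With $W$ a Brownian motion, let $\dd X_t=m(t)u_x(t,X_t)\dd t+\dd W_t$ and $X_0=h$. Define
\[
 \gamma_\nu(t)=\E u_x(t,X_t)^2,\qquad \Phi_\nu(t)=\int_0^t\gamma_\nu(s)\dd s.
\]
For $\xi\in\X$, let $r$ be the inverse of $\xi'$ on $[0,3/2]$, and set $\xi^*(t)=\int_0^tr=tr(t)-\xi(r(t))$. We call $T\in(\xi'(1),\xi'(3/2))$ a \emph{horizon} for $\xi$; it is then a horizon for all nearby mixtures. The first-variation function is
\[
 F=F_{\xi,\nu}=\xi^*-\Phi_\nu\quad\text{on }[0,T].
\]
We also call the image of the Parisi measure under $\xi'$ the Parisi measure. It has the same type.

\begin{proposition}[{\cite[Proposition~1.1]{JTphase}, \cite{Chen}}]\label{prop:criterion}
The measure $\nu$ is the Parisi measure of $\xi$ if and only if it is supported on the set of minimizers of $F_{\xi,\nu}$. In that case, $F'=0$ and $F''\ge0$ on $\supp\nu$.
\end{proposition}

Indeed, the function $G_\mu(q)$ of \cite{JTphase} is $\frac12F(\xi'(q))$ plus a constant, and $F'>0$ on $[\xi'(1),T]$.

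\subsection{Derivatives of the first-variation function}

For a polynomial $P(y_1,y_2,\dots)$, write $\langle P\rangle_t=\E P(u_1,u_2,\dots)(t,X_t)$. For $a\in[0,1]$, let
\[
 \mathcal L_aP=\frac12\sum_{i,j}y_{i+1}y_{j+1}\partial_i\partial_jP-\frac a2\sum_i\sum_{j=1}^{i-1}\binom ijy_{j+1}y_{i-j+1}\partial_iP.
\]
By It\^o's formula, $\langle P\rangle_t$ is Lipschitz with derivative $\langle\mathcal L_{m(t)}P\rangle_t$; compare \cite[Lemma~2]{ACprop}. Define
\[
 \Gamma_j(t,a)=\langle\mathcal L_a^jy_1^2\rangle_t,\qquad D_j(t,a)=r^{(j)}(t)-\Gamma_j(t,a).
\]
These are polynomials in $a$ whose coefficients are Lipschitz in $t$, and
\begin{equation}\label{eq:D}
 \partial_tD_j(t,a)=D_{j+1}(t,a)+O(|m(t)-a|)\quad\text{for a.e.\ }t.
\end{equation}
Direct computation gives
\begin{equation}\label{eq:Gammas}
 \Gamma_1=\langle y_2^2\rangle_t,\qquad \Gamma_2=\langle y_3^2\rangle_t-aB(t),\qquad B(t)=2\langle y_2^3\rangle_t,\qquad \Gamma_3(t,0)=\langle y_4^2\rangle_t.
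\end{equation}
The functions $\Gamma_1$ and $B$ are bounded below by a positive constant. We have $F'=D_0$ and $F''=D_1$, which do not depend on $a$, and $F'''(t)=D_2(t,m(t))$. Hence, as measures on $(0,T)$,
\begin{equation}\label{eq:beam}
 F^{(4)}=g(t)\dd t+B(t)\nu(\mathrm dt),\qquad g(t)=D_3(t,m(t)).
\end{equation}

A \emph{gap} is a bounded component of $\R\setminus\supp\nu$. On a gap $(s,s')$ of the Parisi measure, $m$ equals a constant $a$, and $F-\min F\ge0$ has double zeros at $s$ and $s'$. Rolle's theorem and the remainder formula for Hermite interpolation show that
\begin{equation}\label{eq:gap}
 \text{each of }\ D_1=0,\quad D_2(\cdot,a)=0,\quad D_3(\cdot,a)\ge0\ \text{ holds somewhere in }(s,s').
\end{equation}
Arguments of this kind exclude gaps in \cite{ZhouSK,Lopatto,Pei}.

\subsection{Dependence on the data}

The next two lemmas are proved in Appendix~\ref{app}. In both, $\nu$ and $\tilde\nu$ are probability measures on $[0,T]$, the fields satisfy $|h|,|\tilde h|\le R$, and tildes mark the objects attached to $(\tilde\nu,\tilde h)$. We set
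\[
 M(t)=\int_t^T(m-\tilde m)\dd s,
\]
and write $\|\cdot\|_p$ for the norm of $L^p[0,T]$. The constants are uniform for bounded $T$ and $R$.

\begin{lemma}\label{lem:lip}
For every polynomial $P$ and $t\in[0,T]$,
\[
 \bigl|\langle P\rangle_t-\langle P\rangle^{\sim}_t\bigr|\le C_P\bigl(\|M\|_2+|M(0)|+|M(t)|+|h-\tilde h|\bigr).
\]
In particular, the left side is at most $C_P'(\|m-\tilde m\|_1+|h-\tilde h|)$.
\end{lemma}

\begin{lemma}\label{lem:convex}
Let $T$ be a horizon for $\xi$ and $\tilde\xi$, and let $F=F_{\xi,\nu}$ and $\tilde F=F_{\tilde\xi,\tilde\nu}$. If $\int F\dd(\tilde\nu-\nu)\ge0$ and $\int\tilde F\dd(\nu-\tilde\nu)\ge0$, then
\[
 \|M\|_2^2\le C\bigl(\|r'-\tilde r'\|_2^2+|h-\tilde h|^2+|h-\tilde h|\,|M(0)|\bigr).
\]
\end{lemma}

Any two Parisi measures with a common horizon satisfy the hypothesis of Lemma~\ref{lem:convex}. Hence the Parisi measure is weakly continuous in $(\xi,h)$, and its functions $D_j$ are jointly continuous in $(\xi,h,t,a)$.

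\subsection{Stability of the type}

\begin{definition}
A point $t$ in the support of the Parisi measure is \emph{regular} if no $a\in[0,1]$ satisfies $D_1(t)=D_2(t,a)=0\le D_3(t,a)$.
\end{definition}

A point with $F''>0$ is regular. So is every point of a closed interval on whose interior $\nu$ has a density bounded below. To see this, note that $D_2(t,a)=0$ has a unique solution $a=G(t)$, which is continuous in $t$. Inside the interval $F$ is constant, so $m=G$, and \eqref{eq:beam} gives $D_3(t,G(t))\le-c$. This inequality extends to the endpoints by continuity.

\begin{proposition}\label{prop:stability}
Let $h=0$, and let $\nu$ be the Parisi measure of $\xi$. Suppose that $\supp\nu$ has finitely many components, consists of regular points, and equals the set of minimizers of $F$. Let $\rho>0$ be small. For all $\tilde\xi$ close to $\xi$, the support of the Parisi measure of $\tilde\xi$ has exactly one component within distance $\rho$ of each component of $\supp\nu$, and no others. An interval gives an interval, and an isolated point with $F''>0$ gives an isolated point.
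\end{proposition}

\begin{proof}
Let $\xi_j\to\xi$, with Parisi measures $\nu_j$. Then $\nu_j\to\nu$ weakly and $F_j\to F$ in $C^2$. By weak convergence, every point of $\supp\nu$ is a limit of points of $\supp\nu_j$. Every limit of such points minimizes $F$. So $\supp\nu_j\to\supp\nu$ in the Hausdorff distance.

Suppose that, for infinitely many $j$, some gap of $\nu_j$ has both endpoints within $\rho$ of the same component. By Hausdorff convergence, a subsequence of these gaps shrinks to a point of $\supp\nu$. By \eqref{eq:gap}, this point is not regular, a contradiction. Thus there is exactly one nearby component. It has positive length if the limiting component does. If $F''(t)>0$, then $F_j$ is strictly convex near $t$ and has at most one minimizer there.
\end{proof}

\section{Contact points of high order}\label{sec:contact}

In this section and the next, $h=0$. Write $\phi=\gamma_{\delta_0}$ and $\Phi_0=\Phi_{\delta_0}$. For $\nu=\delta_0$, we have $u_x=\tanh x$, and the law of $X_t$ has density $e^{-t/2}\cosh x$ with respect to that of $W_t$. Therefore
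\begin{equation}\label{eq:phi}
 1-\phi(t)=e^{-t/2}t^{-1/2}\psi(1/t),\qquad \psi(s)=\frac1{\sqrt{2\pi}}\int_\R e^{-sx^2/2}\sech x\dd x,
\end{equation}
where $\psi$ is smooth and positive on $[0,\infty)$. By \eqref{eq:Gammas}, $0<\phi'<1$ on $(0,\infty)$, while $\phi'(0)=1$ and $\phi''(0)=-2$. The Legendre transform of $\Phi_0$ is
\[
 \Xi(q)=\int_0^q\phi^{-1}(s)\dd s,\qquad 0\le q\le1.
\]
It is finite at $q=1$, and $\Xi(q)\ge q^2/2+c_0q^3$ on $[0,1]$ for some $c_0>0$.

\subsection{One contact point}

\begin{lemma}\label{lem:contact}
Let $n\ge2$ and $0<\vartheta\le1$. There exist $q_*<1$ arbitrarily close to $1$ and a polynomial
\begin{equation}\label{eq:form}
 \xi_*(q)=\frac\vartheta2q^2+\sum_{p\in\mathscr P}c_pq^p,\qquad c_p>0,\quad \mathscr P\subset\{6,8,10,\dots\},
\end{equation}
with $|\mathscr P|\ge2n$, such that $\Xi-\xi_*$ is positive on $(0,1]\setminus\{q_*\}$ and vanishes to order exactly $2n$ at $q_*$.
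\end{lemma}

\begin{proof}
\emph{Step 1: Asymptotics.}
Put $q=e^{-y}$, $\tau(y)=\phi^{-1}(e^{-y})$ and $\Omega(y)=\Xi(e^{-y})$. By \eqref{eq:phi}, the first derivative of $\log(-\log\phi(t))$ tends to $-1/2$ as $t\to\infty$, and the higher derivatives tend to $0$. Inverting, we find that $\tau(y)\sim2\log(1/y)$ as $y\to0$, and that $\tau(\delta x)-\tau(\delta)\to-2\log x$ in $C^\infty_{\mathrm{loc}}(0,\infty)$ as $\delta\to0$. Since $\Omega'=-e^{-y}\tau$,
\begin{equation}\label{eq:Omega}
 \delta\,\Omega''(\delta x)\longrightarrow 2/x\quad\text{in }C^\infty_{\mathrm{loc}}(0,\infty).
\end{equation}

\emph{Step 2: Quadrature.}
The Gauss rule with $d$ nodes for the weight $e^{-s}\dd s$ on $(0,\infty)$ has positive nodes and weights. Its error on a function $f$ is $\int_0^\infty\frac{f^{(2d)}(\bar s)}{(2d)!}\mathsf p(s)^2e^{-s}\dd s$, where $\mathsf p$ is the monic polynomial vanishing at the nodes and $\bar s$ lies between $0$ and the maximum of $s$ and the nodes. Take $f(s)=e^{-s(x-1)}$ with $x>0$, whose integral is $1/x$. The error is positive for $x\ne1$ and vanishes to order exactly $2d$ at $x=1$. Adding the rules with $n-1$ and $2n$ nodes, we obtain at least $2n$ distinct $s_j>0$ and weights $w_j>0$ such that
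\[
 \mathsf e(x)=\frac2x-\sum_jw_je^{-s_jx}
\]
is positive for $x\ne1$ and vanishes to order exactly $2n-2$ at $x=1$.

\emph{Step 3: The polynomial.}
Let $\delta\to0$, and set $L=\tau(\delta)\sim2\log(1/\delta)$ and $A=\Xi(1)-\vartheta/2>0$. Choose even integers $p_j\sim s_j/\delta$, $p_-\sim L/(2A)$ and $p_+\sim3L/(2A)$. Consider
\[
 \xi_*(q)=\frac\vartheta2q^2+c_-q^{p_-}+c_+q^{p_+}+\sum_j\frac{\tilde w_j}{\delta p_j^2}q^{p_j},\qquad E(y)=\Omega(y)-\xi_*(e^{-y}),
\]
with $\tilde w_j=w_j$ for $j>2n-2$. The conditions $E^{(i)}(\delta)=0$, $0\le i<2n$, form a linear system for $c_\pm,\tilde w_1,\dots,\tilde w_{2n-2}$. Divide the equation $i=1$ by $L$, and multiply each equation $i\ge2$ by $\delta^{i-1}$. By \eqref{eq:Omega}, the system converges to
\[
 c_-+c_+=A,\qquad c_-+3c_+=2A,\qquad \sum_j(\tilde w_j-w_j)s_j^ie^{-s_j}=0\quad(0\le i\le2n-3).
\]
This system is nonsingular. So for small $\delta$ there is a solution, with $c_\pm\to A/2$ and $\tilde w_j\to w_j$. All coefficients are then positive, and $\delta E''(\delta x)\to\mathsf e(x)$ in $C^\infty_{\mathrm{loc}}$. In particular, $E$ vanishes to order exactly $2n$ at $\delta$. We take $q_*=e^{-\delta}$.

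\emph{Step 4: The sign.}
Uniformly for $0<y\le L^{-3}$,
\[
 yE''(y)=2+o(1)-\sum_j\tilde w_j\frac y\delta e^{-p_jy}.
\]
This is positive when $y/\delta\notin[1/x_0,x_0]$, for a large fixed $x_0$. On $[1/x_0,x_0]$, the function $\delta E''(\delta x)/(x-1)^{2n-2}$ converges uniformly to a positive limit. Hence $E$ is strictly convex on $[0,L^{-3}]$, and positive there except at $\delta$.

Fix $Y$ with $2Ae^{-Y/(3A)}<c_0$. For $L^{-3}\le y\le Y/L$ and small $\delta$,
\[
 E'(y)\ge-\tau(L^{-3})+c_-p_-e^{-p_-Y/L}>0,
\]
because the first term is $O(\log L)$ and the second is of order $L$. So $E>0$ there. Finally, for $y\ge Y/L$ and small $\delta$,
\[
 \xi_*(q)-\frac\vartheta2q^2\le2Aq^{p_-}\le2Ae^{-Y/(3A)}q^3<c_0q^3.\qedhere
\]
\end{proof}

\subsection{The response to a small atom}

To decide which contact point carries mass at a given temperature, we need one sign. For $0<s\le t$, set
\[
 k(s,t)=\partial_a\Phi_{a\delta_0+(1-a)\delta_t}(s)\big|_{a=1},\qquad \Theta(s)=\Xi(\phi(s))=s\phi(s)-\Phi_0(s),\qquad \kappa(s,t)=\frac{k(s,t)}{\Theta(s)}.
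\]

\begin{lemma}\label{lem:response}
The functions $\kappa$ and $\partial_s\kappa$ are continuous on $\{0<s\le t\}$. For all large $t$, we have $\kappa(t,t)>0$ and $\partial_s\kappa(t,t)<0$.
\end{lemma}

\begin{proof}
Let $\nu=a\delta_0+(1-a)\delta_t$ and $v(s,x)=\E\cosh^a(x+W_{t-s})$. For $s\le t$, the Cole--Hopf transform gives $u=a^{-1}\log v-t/2$, and the law of $X_s$ has density $v(s,\cdot)/v(0,0)$ with respect to that of $W_s$. So $\partial_a\gamma_\nu(s)$ exists and is jointly continuous in $(a,s,t)$. This proves the first assertion.

Let $Z_a=\E\cosh^aW_t$. It\^o's formula gives
\[
 \Phi_\nu(t)=\frac2a\bigl(\E u(t,X_t)-u(0,0)\bigr)=2\partial_a\bigl(a^{-1}\log Z_a\bigr),\qquad \gamma_\nu(t)=\frac{\E\tanh^2W_t\cosh^aW_t}{Z_a}.
\]
We differentiate at $a=1$, where $X_t$ has the law of $t+W_t$ with an independent random sign. With $Y=\log\cosh X_t$, we obtain
\[
 \Phi_0(t)=2\E Y-t,\qquad k(t,t)=2\Var Y-2\Phi_0(t),\qquad \partial_sk(t,t)=\Cov(\tanh^2X_t,Y).
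\]
In law, $Y=t+W_t-\log2+\log(1+e^{-2(t+W_t)})$, and the last term is exponentially small in $L^2$. Up to errors $O(e^{-ct})$, we therefore have $\E Y=t-\log2$, $k(t,t)=4\log2$, $\Theta(t)=2\log2$ and $\kappa(t,t)=2$.

Since $Y\ge0$, it follows that $\partial_sk(t,t)\le(1-\phi)\E Y\le(1-\phi)t$ for large $t$. On the other hand, \eqref{eq:phi} gives $\Theta'=t\phi'=\frac12(1-\phi)(t+1+o(1))$. Hence
\[
 \Theta\,\partial_s\kappa=\partial_sk-\kappa\,\Theta'\le-(1-\phi)(1+o(1))<0.\qedhere
\]
\end{proof}

\subsection{Several contact points}

We use Descartes' rule of signs: a nonzero combination of $j$ monomials has at most $j-1$ positive zeros, counted with multiplicity.

\begin{proposition}\label{prop:contacts}
Let $\ell\ge1$, $n\ge2$ and $0<\vartheta\le1$. There exist a polynomial $\xi_0$ of the form \eqref{eq:form} with $|\mathscr P|\ge2n\ell$, and points $0<t_1<\dots<t_\ell<\xi_0'(1)$, with the following properties.
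\begin{enumerate}[label=\textup{(\roman*)}]
\item The function $F_0=\xi_0^*-\Phi_0$ vanishes to order exactly $2n$ at each $t_i$, and is positive elsewhere on $(0,T]$. Moreover, $\xi_0(r_0(t_i))=\Theta(t_i)$, where $r_0$ is the inverse of $\xi_0'$.
\item The numbers $\kappa_{ij}=\kappa(t_i,t_j)$ satisfy $\kappa_{jj}>0$, and $\kappa_{ij}>\kappa_{jj}$ for $i<j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:contact} with $n\ell$ in place of $n$, and with $q_*$ so close to $1$ that Lemma~\ref{lem:response} applies at $\phi^{-1}(q_*)$. Take $q_1<\dots<q_\ell$ close to $q_*$, and let $t_i=\phi^{-1}(q_i)$. Then (ii) holds.

Let $z_1,\dots,z_{2n\ell}$ list each $q_i$ exactly $2n$ times. We vary $2n\ell$ of the coefficients $c_p$, $p\in\mathscr P$, and require that the divided differences $[z_1,\dots,z_j](\Xi-\xi_0)$ vanish for $j\le2n\ell$. This linear system is continuous in the nodes. When all nodes equal $q_*$, it is solved by $\xi_*$ and is nonsingular by Descartes' rule. So it has a solution $\xi_0$, which tends to $\xi_*$ as the $q_i$ tend to $q_*$. We have
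\[
 (\Xi-\xi_0)(q)=[z_1,\dots,z_{2n\ell},q](\Xi-\xi_0)\prod_i(q-q_i)^{2n},
\]
and the divided difference is positive in a fixed neighborhood of $q_*$. Outside that neighborhood, $\Xi-\xi_*\ge cq^3$ and $|\xi_0-\xi_*|\le o(1)q^6$. Thus $\Xi-\xi_0$ vanishes to order exactly $2n$ at each $q_i$, and is positive elsewhere on $(0,1]$. In particular, $r_0(t_i)=q_i$.

Young's inequality gives $F_0(t)\ge(\Xi-\xi_0)(\phi(t))$ for all $t$, and $F_0(t)\le(\Xi-\xi_0)(r_0(t))$ when $r_0(t)<1$. This proves (i).
\end{proof}

\section{Unfolding the contact points}\label{sec:unfolding}

\subsection{The limiting problem}

For a finite signed measure $\pi$, let $V\pi(x)=\frac16\int(x-y)_+^3\pi(\mathrm dy)$, so that $(V\pi)^{(4)}=\pi$. Let $\|\cdot\|$ denote the norm of $W^{4,\infty}(-1,1)$. The next lemma solves the beam problem with a prescribed contact set, in a way that tolerates small errors.

\begin{lemma}\label{lem:profile}
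Let $K\subset(-1,1)$ be nonempty and compact, with finitely many components. For all large $n$, there exist a polynomial $Q^0$ of degree less than $2n$, a positive measure $\pi^0$ on $K$, a constant $c>0$, and linear maps $\mathsf Q$ and $\Pi$ on $W^{4,\infty}(-1,1)$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $x^{2n}+Q^0+V\pi^0\ge cx^{2n}$ for $|x|\ge1$.
\item The values of $\mathsf Q$ are polynomials of degree less than $2n$, and those of $\Pi$ are signed measures on $K$. Both maps are bounded for the $W^{4,1}$ norm, with the total variation norm on measures.
\item If $\|E\|\le c$, then $\pi=\pi^0+\Pi E$ is a positive measure with support $K$, and its density is bounded below on the interior of $K$. The function
\[
 x^{2n}+Q^0+\mathsf QE+V\pi+E
\]
vanishes on $K$, is positive on $[-1,1]\setminus K$, and has positive second derivative at the isolated points of $K$.
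\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: A smooth load.}
Let $d(x)=\operatorname{dist}(x,K)$. Choose a function $H$ that is smooth and positive on $\R\setminus K$, equals $d^2+d^3$ near each isolated point of $K$, and equals $d^3-d^4$ near each interval of $K$. Let $\pi_1$ have density $24$ on $K$, mass $12$ at each isolated point, and mass $6$ at each endpoint of an interval. Then $H^{(4)}-\pi_1$ is constant near each component of $K$. So $S=H-V\pi_1$ is smooth on $\R$.

\emph{Step 2: Correcting errors.}
Set $\Pi_0E=-E^{(4)}\mathbf 1_K\dd x$. The function $E+V\Pi_0E$ is a cubic polynomial on each interval of $K$. Let $\Lambda E$ be the vector listing the four coefficients of each such cubic, together with the value and derivative of $E+V\Pi_0E$ at each isolated point. The map $\Lambda$ is bounded for the $W^{4,1}$ norm. It is onto, as one sees from smooth functions that are cubic near each component. By density, it remains onto on the polynomials of some bounded degree. Choose a linear map $\mathsf Q$ into these polynomials, factoring through $\Lambda$, with $\Lambda\mathsf QE=-\Lambda E$. Set $\Pi E=\Pi_0(E+\mathsf QE)$.

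The function $Z=E+\mathsf QE+V\Pi E$ satisfies $\|Z\|\le C\|E\|$, and $Z=Z'=0$ on $K$. Therefore $|Z|\le C\|E\|d^2$ near isolated points, and $|Z|\le C\|E\|d^4$ near intervals. Also, $\Pi E$ has density at most $C\|E\|$ in absolute value. So there is $c_1>0$ such that, when $\|E\|\le2c_1$, the measure $\pi_1+\Pi E$ and the function $H+Z$ have the properties in (iii).

\emph{Step 3: A polynomial load.}
Let $S_1$ be a polynomial close to $S$ in $C^4[-2,2]$, and set $E_n=S_1+(2x/3)^{2n}-S$. For large $n$, the norm $\|E_n\|$ is as small as we wish; in particular, $\|E_n\|\le c_1$. Consider
\[
 H_n=S_1+(2x/3)^{2n}+\mathsf QE_n+V(\pi_1+\Pi E_n).
\]
On $1\le|x|\le2$, it is at least $H$ minus a small constant, hence positive. On $|x|\ge2$, the term $(2x/3)^{2n}$ dominates for large $n$, since the other terms are bounded by a polynomial independent of $n$. Multiplying $H_n$ by $(3/2)^{2n}$ defines $Q^0$ and $\pi^0$, and (i) follows. For (iii), apply Step~2 to $E_n+(2/3)^{2n}E$.
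\end{proof}

\subsection{Parameter choices}

Fix sets $K_1,\dots,K_\ell$ as in Lemma~\ref{lem:profile}, and an integer $n\ge2$ that is large enough for all of them. We attach the index $i$ to the objects given by the lemma for $K_i$. There are two cases, according to the first letter of the desired words:
\[
 \text{(P)}\quad\vartheta=\tfrac12;\qquad\qquad\text{(I)}\quad\vartheta=1\text{ and }\ell=1.
\]
Take $\xi_0$ and $t_i$ from Proposition~\ref{prop:contacts}, and fix a horizon $T$ for $\xi_0$. Let $A_i=F_0^{(2n)}(t_i)/(2n)!>0$, and let $B_0$ be the function $B$ for $\delta_0$.

By Lemma~\ref{lem:lip}, there is $C_1$ such that
\begin{equation}\label{eq:C1}
 |\Phi_\nu(t_i)-\Phi_0(t_i)|\le\tfrac12C_1\Theta(t_i)\,\nu((0,T])\quad\text{for all $\nu$ and $i$}.
\end{equation}
Choose positive numbers $d_1,\alpha_1,d_2,\alpha_2,\dots$ in this order, so that, with $\theta_i=\alpha_i\kappa_{ii}+d_i$,
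\begin{equation}\label{eq:order}
 d_j>\theta_i+C_1\alpha_i,\qquad \alpha_j(\kappa_{ij}-\kappa_{jj})>d_j-d_i\qquad(i<j).
\end{equation}
This is possible by Proposition~\ref{prop:contacts}(ii), and it gives $\theta_1<\dots<\theta_\ell$. Define $\lambda_i>0$ by
\[
 \alpha_i=A_i\lambda_i^{2n-3}\pi_i^0(\R)/B_0(t_i).
\]
The only remaining parameter is a small $\sigma>0$. We set
\[
 \eps=\sigma^{2n-3},\qquad \sigma_i=\lambda_i\sigma,\qquad b_i=1+\theta_i\eps.
\]
The $i$th inverse temperature will be $\sqrt{b_i}$. In case (I), we also take a number $\zeta\in[-\eps,0]$. The constants below do not depend on $\sigma$ or $\zeta$.

\subsection{The fixed point}

Let $\mathcal K$ be the set of all $\mathbf v=(\nu_i,Q_i)_{i\le\ell}$ such that
\begin{itemize}
\item $\nu_i$ is a probability measure on $\{0\}\cup(t_i+\sigma_iK_i)$ with $\nu_i((0,T])\le2\alpha_i\eps$;
\item $Q_i$ is a polynomial of degree less than $2n$ whose coefficients are within $1$ of those of $Q_i^0$.
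\end{itemize}
This set is convex, and compact for the weak topology on the measures. By Lemma~\ref{lem:lip}, each $\Gamma_j(t,m_i(t))$ for $\nu_i$ differs from $\Gamma_j(t,1)$ for $\delta_0$ by $O(\eps)$. Likewise, the function $B_i$ for $\nu_i$ is $B_0+O(\eps)$.

\medskip\noindent\emph{The mixture attached to $\mathbf v$.}
Let $J_i$ be the cubic Taylor polynomial of $\Phi_{\nu_i}-\Phi_0$ at $t_i-\sigma_i$, a point outside $\supp\nu_i$. Its coefficients are $O(\eps)$. We seek $\xi$ such that, for each $i$,
\begin{equation}\label{eq:jets}
 R_i(t):=(b_i\xi)^*(t)-\Phi_0(t)-J_i(t)-A_i\sigma_i^{2n}Q_i\Bigl(\frac{t-t_i}{\sigma_i}\Bigr)\quad\text{vanishes to order at least $2n$ at $t_i$}.
\end{equation}
In case (P), we keep $c_2=1/4$. In case (I), we define $c_2=1/2+O(\eps)$ by
\begin{equation}\label{eq:c2}
 (2b_1c_2)^{-1}=u_{xx}(0,0)^2+\zeta,
\end{equation}
where $u$ is the solution for $\nu_1$. We solve \eqref{eq:jets} by varying $2n\ell$ of the coefficients $c_p$, $p\in\mathscr P$, of $\xi_0$.

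The derivative of $\xi\mapsto\xi^*$ at $\xi_0$ in a direction $\eta$ is $-\eta\circ r_0$. By Descartes' rule, the map from these coefficients to the derivatives of $\xi^*$ of order less than $2n$ at $t_1,\dots,t_\ell$ has invertible differential. At $\xi_0$, these derivatives agree with those of $\Phi_0$, and \eqref{eq:jets} asks us to change them by $O(\sigma)$. The implicit function theorem gives a solution $\xi=\xi_{\mathbf v}$, continuous in $(\mathbf v,\zeta)$, whose coefficients are within $O(\sigma)$ of those of $\xi_0$. For small $\sigma$, it is an even polynomial in $\X$.

\medskip\noindent\emph{Rescaling.}
Let $F_i=F_{b_i\xi,\nu_i}$ and $t=t_i+\sigma_ix$. Let $\pi_i$ be the image under $t\mapsto x$ of the measure $B_i\nu_i/(A_i\sigma_i^{2n-3})$ restricted to $(0,T]$. Define $E_i$ by
\begin{equation}\label{eq:rescaled}
 \frac{F_i(t_i+\sigma_ix)}{A_i\sigma_i^{2n}}=x^{2n}+Q_i(x)+V\pi_i(x)+E_i(x).
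\end{equation}
Explicitly, $A_i\sigma_i^{2n}E_i(x)=R_i(t)-A_i(t-t_i)^{2n}-S_i(t)$, where
\[
 S_i=\Phi_{\nu_i}-\Phi_0-J_i+V\bigl(\mathbf 1_{(0,T]}B_i\nu_i\bigr).
\]
We have $R_i^{(2n)}(t)=(2n)!A_i+O(\sigma+|t-t_i|)$. By \eqref{eq:beam}, $S_i^{(4)}$ is the difference of the functions $\Gamma_3(t,m(t))$ for $\nu_i$ and $\delta_0$, so it is $O(\eps)$. Also, $S_i$ and its first three derivatives vanish at $t_i-\sigma_i$. Since $\eps\sigma^4=\sigma^{2n+1}$, integration gives
\begin{equation}\label{eq:error}
 |E_i^{(j)}(x)|\le C\sigma(1+|x|)^{2n+1-j},\qquad 0\le j\le4,\quad 0<t<T.
\end{equation}
In particular, $\|E_i\|\le C\sigma$. Weak convergence of $\nu_i$ implies convergence of $m_i$ in $L^1$. Hence $E_i$ is continuous in $(\mathbf v,\zeta)$ as an element of $W^{4,1}(-1,1)$.

\medskip\noindent\emph{The map.}
Send $\mathbf v$ to $(\nu_i',Q_i')_{i\le\ell}$, where $Q_i'=Q_i^0+\mathsf Q_iE_i$. The probability measure $\nu_i'$ on $\{0\}\cup(t_i+\sigma_iK_i)$ is defined by requiring that $B_i\nu_i'/(A_i\sigma_i^{2n-3})$, restricted to $(0,T]$, have image $\pi_i^0+\Pi_iE_i$. Here $B_i$ is still computed from $\nu_i$. By the choice of $\lambda_i$,
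\begin{equation}\label{eq:mass}
 \nu_i'((0,T])=(\alpha_i+O(\sigma))\eps.
\end{equation}
For small $\sigma$, this is a map from $\mathcal K$ to itself, jointly continuous in $(\mathbf v,\zeta)$. By the Schauder--Tychonoff theorem, it has a fixed point. At any fixed point,
\begin{equation}\label{eq:fixed}
 Q_i=Q_i^0+\mathsf Q_iE_i,\qquad \pi_i=\pi_i^0+\Pi_iE_i.
\end{equation}

\subsection{The sign of the first-variation function}

\begin{proposition}\label{prop:sign}
There is $\rho>0$ such that, for all small $\sigma$, every fixed point has the following properties for each $i$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The support of $\nu_i$ is $\{0\}\cup(t_i+\sigma_iK_i)$, and $t_i-\sigma_i>\rho$. The density of $\nu_i$ is bounded below on the interior of the support, and $F_i''>0$ at its positive isolated points.
\item On $[\rho,T]$, we have $F_i\ge0$, with equality exactly on $t_i+\sigma_iK_i$.
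\item We have $F_i(0)=F_i'(0)=0$. In case \textup{(P)}, $F_i''\ge1/2$ on $[0,\rho]$. In case \textup{(I)}, $F_1''(0)=\zeta$ and $F_1'''\ge1$ on $[0,\rho]$.
\end{enumerate}
\end{proposition}

\begin{proof}
We choose $\rho$ small, independently of $\sigma$, and treat four regions.

\emph{Step 1: $F_i$ near $t_i$.}
By \eqref{eq:rescaled}, \eqref{eq:fixed} and Lemma~\ref{lem:profile}(iii), assertion (i) holds, and so does (ii) for $|x|\le1$. For $1\le|x|\le\rho/\sigma_i$, Lemma~\ref{lem:profile}(i) and \eqref{eq:error} show that \eqref{eq:rescaled} is at least $(c-C\sigma|x|)x^{2n}$. This is positive if $\rho$ is small.

\emph{Step 2: $F_j$ near $t_i$, for $j\ne i$.}
Since $\partial_b(b\xi)^*(t)=-\xi(q)$ where $b\xi'(q)=t$, Proposition~\ref{prop:contacts}(i) gives
\[
 (b_j\xi)^*(t_i)-(b_i\xi)^*(t_i)=\eps(\theta_i-\theta_j)\Theta(t_i)+o(\eps).
\]
By \eqref{eq:mass}, the distribution functions of $\nu_l$ and of $(1-\alpha_l\eps)\delta_0+\alpha_l\eps\delta_{t_l}$ are at distance $O(\sigma\eps)$ in $L^1$. Lemma~\ref{lem:lip} and the definition of $\kappa$ then give
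\[
 \Phi_0(t_i)-\Phi_{\nu_l}(t_i)=\eps\alpha_l\kappa_{il}\Theta(t_i)+o(\eps),\qquad i\le l.
\]
For $i>j$, we use \eqref{eq:C1} instead. Altogether,
\[
 \frac{F_j(t_i)-F_i(t_i)}{\eps\,\Theta(t_i)}\ge o(1)+
 \begin{cases}
 d_i-d_j+\alpha_j(\kappa_{ij}-\kappa_{jj}),&i<j,\\
 d_i-\theta_j-C_1\alpha_j,&i>j.
 \end{cases}
\]
Both constants are positive by \eqref{eq:order}. Since $(F_j-F_i)'=O(\eps)$ on $[0,T]$, we may decrease $\rho$ so that $F_j>F_i\ge0$ for $|t-t_i|\le\rho$.

\emph{Step 3: Near the origin.}
We have $F_i(0)=F_i'(0)=0$ because $u$ is even. As $\sigma\to0$, the functions $F_i$, $F_i''$ and $F_i'''$ converge uniformly to the corresponding functions for $F_0$. In case (P), $F_0''(0)=1$. In case (I), $F_0'''(0)=-\phi''(0)=2$, and $F_1''(0)=\zeta$ by \eqref{eq:c2}. This gives (iii), after decreasing $\rho$ again.

\emph{Step 4: Elsewhere.}
On the rest of $[\rho,T]$, the function $F_0$ is bounded below by a positive constant. So $F_i>0$ there for small $\sigma$.
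\end{proof}

\section{Generic finiteness}\label{sec:generic}

We now allow any external field. All objects in this section refer to Parisi measures.

\subsection{Accumulation of gaps}

\begin{proposition}\label{prop:flat}
If $\supp\nu$ has infinitely many components, then there exist $t_*\in\supp\nu$ and $a_*\in[0,1]$ such that $D_j(t_*,a_*)=0$ for all $j\ge0$.
\end{proposition}

\begin{proof}
There are infinitely many gaps, and they accumulate at some $t_*\in\supp\nu$ from one side. We treat accumulation from the right and set $a_*=m(t_*)$. The other case follows by reflecting $t$, which preserves \eqref{eq:beam}, with $a_*=m(t_*-)$. To simplify notation, translate so that $t_*=0$, and subtract $\min F$ from $F$. Let $e(t)=m(t)-a_*$, which is nonnegative and nondecreasing for $t>0$.

By Proposition~\ref{prop:criterion} and \eqref{eq:gap}, $D_j(0,a_*)=0$ for $j\le2$. Suppose that $j\ge3$ is the first index with $D_j(0,a_*)\ne0$. Integrating \eqref{eq:D} repeatedly, we find
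\begin{equation}\label{eq:g}
 g(t)=c_*t^{j-3}(1+o(1))+O(e(t))\quad\text{as }t\downarrow0,\qquad c_*=\frac{D_j(0,a_*)}{(j-3)!}\ne0.
\end{equation}

\emph{Step 1: A bound on the mass.}
Let $(s,s')$ be a gap with $0<s<s'$ and $s'$ small. By \eqref{eq:gap}, $F'''$ vanishes at some $\bar s\in(s,s')$, and also $F'''(0+)=0$. So \eqref{eq:beam} and \eqref{eq:g} give
\[
 c\,e(\bar s)\le\int_{(0,\bar s]}B\dd\nu=-\int_0^{\bar s}g\dd t\le C(s')^{j-2}+Cs'e(\bar s).
\]
Hence $e=O((s')^{j-2})$ on the gap, where it is constant. Therefore
\begin{equation}\label{eq:g2}
 g(t)=c_*t^{j-3}+o\bigl((s')^{j-3}\bigr)\quad\text{uniformly on }(s,s').
\end{equation}

\emph{Step 2: Signs at the ends of a gap.}
Both $F$ and $F'$ vanish at $s$ and $s'$, and $F^{(4)}=g$ between them. With $y=(t-s)/(s'-s)$, integration by parts gives
\begin{gather*}
 F''(s)=(s'-s)\int_s^{s'}y(1-y)^2g\dd t,\\
 -F'''(s+)=\int_s^{s'}(1-y)^2(1+2y)g\dd t,\qquad F'''(s'-)=\int_s^{s'}y^2(3-2y)g\dd t.
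\end{gather*}
The three weights are positive. Each has a fixed fraction of its mass on $y\ge1/2$, where $t\ge s'/2$. By \eqref{eq:g2}, all three integrals have the sign of $c_*$ when $s'$ is small.

\emph{Step 3: The contradiction.}
If $c_*<0$, then $F''(s)<0$, contrary to Proposition~\ref{prop:criterion}. If $c_*>0$, every gap near $0$ has $F'''(s+)<0<F'''(s'-)$. Consider the left endpoint $s$ of one such gap. If $s$ is the right endpoint of another gap, then $F'''(s-)>0$. Otherwise, zeros of $F$ accumulate at $s$ from the left, and Rolle's theorem gives $F'''(s-)=0$. In both cases, \eqref{eq:beam} yields $F'''(s+)\ge F'''(s-)\ge0$, a contradiction.
\end{proof}

\subsection{Oscillating perturbations}

Let $\mathcal B_R$ be the set of $\xi\in\X$ for which there exist
\[
 b\in[1/R,R],\qquad |h|\le R,\qquad t\in[0,b\xi'(1)],\qquad a\in[0,1]
\]
such that the Parisi measure of $b\xi$ with field $h$ satisfies $D_j(t,a)=0$ for $0\le j\le15$. By compactness and the continuity of $D_j$, the set $\mathcal B_R$ is closed in $\X$.

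\begin{proposition}\label{prop:thin}
The set $\mathcal B_R$ has empty interior in $\X$, and $\mathcal B_R\cap\Xev$ has empty interior in $\Xev$.
\end{proposition}

\begin{proof}
Suppose otherwise. Then the interior contains a mixture $\xi$ with $c_p\ge c3^{-p}$ for all even $p$, since such mixtures are dense. For $\omega\ge1$ and $z\in\R^7$, set
\[
 \eta_z(q)=\sum_{j=1}^7z_j\bigl(\cos(j\omega q)-1\bigr),\qquad \xi_z=\xi+\eta_z.
\]
The function $\eta_z$ is even and entire. So there is a ball $Z_\omega\subset\R^7$ about $0$ on which $\xi_z$ belongs to $\mathcal B_R$ and to a small neighborhood of $\xi$ that does not depend on $\omega$. The constants below depend on $\xi$ and $R$, but not on $\omega$.

For each $z\in Z_\omega$, choose $(b,h,t,a)$ as in the definition of $\mathcal B_R$. Let $\mathsf m(s)=\int_s^\infty(1-m)$ for the corresponding Parisi measure, and set
\[
 \mathbf x(z)=\bigl(b,h,t,a,\mathsf m(0),\mathsf m(t)\bigr).
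\]
These vectors lie in a bounded subset of $\R^6$. We claim that, for large $\omega$,
\begin{equation}\label{eq:claim}
 |z-\tilde z|\le C|\mathbf x(z)-\mathbf x(\tilde z)|\qquad\text{whenever }|\mathbf x(z)-\mathbf x(\tilde z)|\le c.
\end{equation}
Granting this, $Z_\omega$ is a finite union of Lipschitz images of subsets of $\R^6$. It then has Lebesgue measure zero in $\R^7$, which is absurd.

To prove \eqref{eq:claim}, let $\Delta=|\mathbf x(z)-\mathbf x(\tilde z)|+\omega^2|z-\tilde z|$. Since $b$ and $\tilde b$ are close, $T=b\xi'(5/4)$ is a horizon for both $b\xi_z$ and $\tilde b\xi_{\tilde z}$. These mixtures differ by at most $C\Delta$ in $C^2[0,3/2]$, so $\|r'-\tilde r'\|_\infty\le C\Delta$. Since $M=\tilde{\mathsf m}-\mathsf m$ and $\tilde{\mathsf m}$ is one-Lipschitz, $|M(0)|+|M(t)|\le C\Delta$. Lemma~\ref{lem:convex} gives $\|M\|_2\le C\Delta$. Then Lemma~\ref{lem:lip} and the Lipschitz continuity of $\tilde\Gamma_j$ give
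\[
 |r^{(j)}(t)-\tilde r^{(j)}(\tilde t)|=|\Gamma_j(t,a)-\tilde\Gamma_j(\tilde t,\tilde a)|\le C\Delta,\qquad 0\le j\le15.
\]
Let $q=r(t)$ and $\tilde q=\tilde r(\tilde t)$, so that $|q-\tilde q|\le C\Delta$. For $i\ge2$, the derivative $b\xi_z^{(i)}(q)$ is a universal polynomial in $1/r'(t),r''(t),\dots,r^{(i-1)}(t)$, and $r'$ is bounded below. Hence $|\xi_z^{(i)}(q)-\xi_{\tilde z}^{(i)}(\tilde q)|\le C\Delta$ for $3\le i\le16$. The derivatives of $\xi_{\tilde z}$ are bounded on $[0,1]$, so
\[
 \max_{3\le i\le16}\bigl|\eta_{z-\tilde z}^{(i)}(q)\bigr|\le C\Delta.
\]
On the other hand,
\[
 \omega^{-i}\eta_z^{(i)}(q)=\frac12\sum_{j=1}^7\sum_\pm(\pm\mathrm ij)^iz_je^{\pm\mathrm ij\omega q}.
\]
The Vandermonde matrix with the fourteen nodes $\pm\mathrm ij$ and the exponents $3\le i\le16$ is invertible. So the maximum above is at least $c\omega^3|z-\tilde z|$, whatever the value of $q$. We conclude that
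\[
 c\omega^3|z-\tilde z|\le C|\mathbf x(z)-\mathbf x(\tilde z)|+C\omega^2|z-\tilde z|.
\]
For large $\omega$, this proves \eqref{eq:claim}.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Take $\mathcal U_R=\X\setminus\mathcal B_R$. It is open and dense by Proposition~\ref{prop:thin}, and Proposition~\ref{prop:flat} gives the finiteness of the type. The residual set is $\bigcap_{R=2}^\infty\mathcal U_R$. For even mixtures, intersect these sets with $\Xev$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:temperature}]
Write $\mathsf w_i=\Pt\mathsf w_i'$, and choose $K_i\subset(-1,1)$ of type $\mathsf w_i'$. Take a fixed point in case (P) with $\sigma$ small, and set $\xi=\xi_{\mathbf v}$ and $\beta_i=\sqrt{b_i}$. Then $\beta_1<\dots<\beta_\ell$. By Proposition~\ref{prop:sign}, $F_i\ge0$ with equality exactly on $\supp\nu_i$. So $\nu_i$ is the Parisi measure of $\beta_i^2\xi$, and it has type $\mathsf w_i$. All its support points are regular, and $F_i''>0$ at the isolated ones. Proposition~\ref{prop:stability} completes the proof.
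\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (ii) follows from Theorem~\ref{thm:generic}. For part (i), words of length at least two that begin with $\Pt$ are covered by Theorem~\ref{thm:temperature}. For the word $\Pt$, take $\xi=q^2/4$ and $\nu=\delta_0$. Then $F''\ge1$, and Proposition~\ref{prop:stability} applies.

Now let $\mathsf w=\It\mathsf w'$ with $\mathsf w'$ nonempty. Choose $K_1$ of type $\mathsf w'$, and fix a small $\sigma$ in case (I). Choose fixed points along a sequence of negative values $\zeta\to0$. By compactness and continuity, we may assume that they converge to a fixed point for $\zeta=0$. Write $\nu^\zeta$, $\xi^\zeta$ and $F^\zeta$ for the corresponding $\nu_1$, $b_1\xi_{\mathbf v}$ and $F_1$.

By Proposition~\ref{prop:sign}, $\nu^0$ is the Parisi measure of $\xi^0$, its support is the set of minimizers of $F^0$, and its positive support points are regular. The origin is also regular. Indeed, $r''(0)=r'''(0)=0$ because $\xi^0$ has no terms of degree $3$ or $4$, and $u_3(0,0)=0$ by symmetry. By \eqref{eq:Gammas}, $D_2(0,a)=aB(0)$ vanishes only at $a=0$. There,
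\[
 D_3(0,0)=-u_4(0,0)^2=-4+O(\eps)<0.
\]
By Proposition~\ref{prop:stability}, there is a neighborhood $\mathcal O$ of $\xi^0$ in which the support of the Parisi measure consists of one component in $[0,\rho)$, followed by a set of type $\mathsf w'$ in $(\rho,T]$.

Fix $\zeta<0$ in our sequence with $\xi^\zeta\in\mathcal O$, and let $\tilde\nu$ be the Parisi measure of $\xi^\zeta$. Its first component contains $0$ \cite[Theorem~1(i)]{ACprop}. Suppose that this component is $\{0\}$. By Proposition~\ref{prop:sign}, $F^\zeta\ge0$ on $\supp\tilde\nu$ and $F^\zeta=0$ on $\supp\nu^\zeta$. So Lemma~\ref{lem:convex} applies to the pair $(\nu^\zeta,\tilde\nu)$, with equal mixtures and fields, and gives $\tilde\nu=\nu^\zeta$. This contradicts Proposition~\ref{prop:criterion}, because $(F^\zeta)''(0)=\zeta<0$.

Thus the first component of $\tilde\nu$ is an interval. By weak continuity of the Parisi measure, the first component contains more than one point for all mixtures near $\xi^\zeta$. All these mixtures have type $\mathsf w$.

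For the word $\It$, the same argument applies with $\nu^\zeta=\delta_0$ and $\xi^\zeta=q^2/(2+2\zeta)$. Here $F^0=t^2/2-\Phi_0$ is positive for $t>0$, and $F^\zeta>0$ on $[\rho,T]$ for small $|\zeta|$.
\end{proof}

\appendix

\section{Lipschitz estimates}\label{app}

We use a standard linear estimate. Suppose that $\mathsf b(t,x)$ and its spatial derivatives are bounded, and that $v_t+\frac12v_{xx}+\mathsf bv_x=-f$ on $[0,t_1]$. Then
\begin{equation}\label{eq:linear}
 \|v(t,\cdot)\|_{C^j}\le C_j\Bigl(\|v(t_1,\cdot)\|_{C^j}+\int_t^{t_1}\|f(s,\cdot)\|_{C^j}\dd s\Bigr).
\end{equation}
This follows by differentiating the Feynman--Kac formula. Since the noise is additive, Gr\"onwall's inequality bounds the derivatives of the flow of $\dd Y=\mathsf b\dd t+\dd W$ in its starting point.

\begin{proof}[Proof of Lemma~\ref{lem:lip}]
Let $v=u-\tilde u$, $\mathsf b=\frac m2(u_x+\tilde u_x)$ and $\mathcal A=\partial_t+\frac12\partial_x^2+\mathsf b\partial_x$. Subtracting the two equations \eqref{eq:pde} gives $\mathcal Av=-\frac12(m-\tilde m)\tilde u_x^2=\frac12M'\tilde u_x^2$. Hence
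\[
 \mathcal A\bigl(v-\tfrac12M\tilde u_x^2\bigr)=-\tfrac12M\,\mathcal A(\tilde u_x^2),
\]
with zero terminal value at $T$. All spatial derivatives of $\mathcal A(\tilde u_x^2)$ are bounded, so \eqref{eq:linear} gives
\begin{equation}\label{eq:v}
 \|v(t,\cdot)\|_{C^j}\le C_j\bigl(|M(t)|+\|M\|_1\bigr).
\end{equation}

Let $\varphi=P(u_1,u_2,\dots)(t,\cdot)$. By \eqref{eq:v}, it suffices to compare $\E\varphi(X_t)$ with $\E\varphi(\tilde X_t)$. Set $w(s,x)=\E[\varphi(X_t)\mid X_s=x]$. By \eqref{eq:linear}, the spatial derivatives of $w$ are bounded, and so they are Lipschitz in $s$. It\^o's formula along $\tilde X$ gives
\[
 \E\varphi(\tilde X_t)-w(0,\tilde h)=-\int_0^t\tilde m(s)\,\E(v_xw_x)(s,\tilde X_s)\dd s+\int_0^tM'(s)\,\E(u_xw_x)(s,\tilde X_s)\dd s.
\]
The first integral is $O(\|M\|_1)$ by \eqref{eq:v}. In the second, the expectation is bounded and Lipschitz in $s$, again by It\^o's formula. Integration by parts bounds that integral by $C(|M(0)|+|M(t)|+\|M\|_1)$. Finally, $w(0,\tilde h)=\E\varphi(X_t)+O(|h-\tilde h|)$ and $\|M\|_1\le\sqrt T\|M\|_2$.
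\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:convex}]
We start from the control argument of \cite{ACunique,JTdyn}, keeping the convexity remainder as in \cite[Appendix~A]{AL}. We then bound that remainder below, uniformly in the measures.

Let $U_t=u_x(t,X_t)$, a martingale with $\dd U_t=u_{xx}\dd W_t$ and $U_T=\tanh X_T$. Let $\dd Y_t=\tilde m(t)U_t\dd t+\dd W_t$ with $Y_0=\tilde h$. The drift of $\tilde u(t,Y_t)$ is $\tilde m(U\tilde u_x-\frac12\tilde u_x^2)\le\frac12\tilde mU^2$. Hence
\[
 \tilde u(0,\tilde h)\ge\E\log\cosh Y_T-\frac T2-\frac12\int_0^T\tilde m\gamma\dd t,
\]
where $\gamma=\gamma_\nu$. Equality holds when $(\tilde\nu,\tilde h)=(\nu,h)$. Set
\[
 I=Y_T-X_T=\tilde h-h-\int_0^T(m-\tilde m)U_t\dd t=I_0-\int_0^TMu_{xx}\dd W_t,\qquad I_0=\tilde h-h-M(0)U_0.
\]
Then $\E U_TI=(\tilde h-h)U_0-\int_0^T(m-\tilde m)\gamma\dd t$. Since $I$ is bounded, Taylor's theorem gives
\[
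 \log\cosh(X_T+I)-\log\cosh X_T\ge U_TI+cI^2\sech^2X_T.
\]
Therefore
\begin{equation}\label{eq:sharp}
 \tilde u(0,\tilde h)-u(0,h)\ge(\tilde h-h)U_0-\frac12\int_0^T(m-\tilde m)\gamma\dd t+c\,\E I^2\sech^2X_T.
\end{equation}

Let $\Sigma=I_0^2+\|M\|_2^2$. The It\^o isometry and the lower bound on $\Gamma_1$ give $\E I^2\ge c\Sigma$. The Burkholder--Davis--Gundy inequality gives $\E I^4\le C\Sigma^2$. By H\"older's inequality,
\[
 \E I^2\le\bigl(\E I^2\sech^2X_T\bigr)^{1/2}\bigl(\E I^4\bigr)^{1/4}\bigl(\E\cosh^4X_T\bigr)^{1/4}.
\]
The last factor is bounded, so $\E I^2\sech^2X_T\ge c\|M\|_2^2$. Adding \eqref{eq:sharp} to the same inequality with the roles exchanged, we obtain
\[
 c\|M\|_2^2\le\frac12\int_0^T(m-\tilde m)(\gamma-\tilde\gamma)\dd t+|h-\tilde h|\,|U_0-\tilde U_0|.
\]
After integration by parts, the hypotheses read
\[
 \int_0^T(r-\gamma)(m-\tilde m)\dd t\ge0\ge\int_0^T(\tilde r-\tilde\gamma)(m-\tilde m)\dd t.
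\]
Since $r(0)=\tilde r(0)=0$ and $M(T)=0$, it follows that
\[
 \int_0^T(m-\tilde m)(\gamma-\tilde\gamma)\dd t\le\int_0^T(m-\tilde m)(r-\tilde r)\dd t=\int_0^TM(r'-\tilde r')\dd t.
\]
By Lemma~\ref{lem:lip}, $|U_0-\tilde U_0|\le C(\|M\|_2+|M(0)|+|h-\tilde h|)$. The Cauchy--Schwarz and Young inequalities now give the result.
\end{proof}

\end{document}
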